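\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\im}{im}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Torsion in the homology of deep covers of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and of any dimension $n$. We show that in every degree $i\neq (n-1)/2$ the torsion in the $i$-th homology of all sufficiently deep finite covers of $M$ is subexponential in the volume, for every integral local system. In particular, every closed arithmetic hyperbolic manifold of even dimension has vanishing torsion growth in all degrees along the directed set of its finite covers. This is the vanishing predicted by Bergeron--Venkatesh and by L\"uck, for towers that are cofinal in the profinite topology.
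\end{abstract}

\section{Introduction}
Let $M=\Gamma\backslash\HH^n$ be a closed hyperbolic manifold and let $L$ be a $\ZZ\Gamma$-module which is free of finite rank over $\ZZ$. The \textbf{normalized torsion} of a subgroup $\Gamma'<\Gamma$ of finite index is
$$
t_i(\Gamma';L)=\frac{\log|\tors H_i(\Gamma';L)|}{[\Gamma:\Gamma']}.
$$
These numbers are bounded, and they are expected to tend to zero along towers of covers unless $n$ is odd and $i=(n-1)/2$. N.~Bergeron and A.~Venkatesh conjectured this for congruence towers and arithmetic coefficients \cite{BV}. W.~L\"uck conjectured it for $L=\ZZ$ and all towers of normal subgroups with trivial intersection, in the setting of aspherical manifolds \cite{Lueck13}.

Torsion growth is known to vanish in the presence of circle actions, suitable amenable subgroups, or amenable covers of small multiplicity \cite{Lueck13,Sauer}. For lattices of higher rank there are the results of Ab\'ert, Gelander and Nikolov \cite{AGN}, of Ab\'ert, Bergeron, Fraczyk and Gaboriau \cite{ABFG}, and of Slutsky \cite{Slutsky}. These methods do not apply to closed hyperbolic manifolds, whose amenable subgroups are cyclic. In dimension three, L\^e proved the expected upper bound \cite{Le}. For $n\geq4$, Bader, Gelander and Sauer bound the logarithm of the torsion by a constant multiple of the volume \cite{BGS}. For Betti numbers more is known: J.~G.~Chen recently proved the $\FF_p$-Singer conjecture for hyperbolic manifolds with virtually RFRS fundamental group \cite{ChenFp}. For one prime $p$ at a time, this bounds the number of cyclic summands of the $p$-torsion. It says nothing about their orders, nor about primes that grow with the cover.

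In this paper we prove the expected vanishing, in all dimensions, when the limit is taken over the directed set of all finite covers (as is done for Betti numbers in \cite{AOS}). We say that a statement holds for \textbf{all sufficiently deep} $\Gamma'$ if it holds for all finite index subgroups of some fixed finite index subgroup of $\Gamma$. The main result, Theorem \ref{main}, is that for every $\eps>0$ and every $i\neq(n-1)/2$
$$
t_i(\Gamma';L)\leq\eps\quad\text{for all sufficiently deep }\Gamma',
$$
provided that $M$ is filled by closed totally geodesic hypersurfaces. This includes all arithmetic manifolds of simplest type, hence all arithmetic manifolds of even dimension, and all manifolds commensurable with a reflection group. The covers need not be regular. The proof has three steps:
\begin{itemize}
\item We find a finite cover and a character $\varphi$, in the span of the classes of totally geodesic hypersurfaces, whose rational Novikov homology vanishes in degrees $i<(n-1)/2$. The position of $\varphi$ forces the $L^2$-homology of $\ker\varphi$ to vanish in these degrees as well.
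\item From these two properties we deduce that the torsion is small after multiplication by an integer that does not depend on the cover. This controls all primes and all exponents at once.
\item What remains has bounded exponent, and is small by Chen's theorem.
\end{itemize}
The first step refines the virtual fibring theorem of Kielak \cite{Kielak} and Fisher \cite{Fisher}, which gives no control over the position of the character. We follow their strategy, with lexicographic orders as in the work of Okun and Schreve \cite{OS}. The use of hypersurfaces to compute the $L^2$-homology of $\ker\varphi$ is due to Chen \cite{ChenTw}. The second step is the main new point. Like \cite{Lueck13,ABFG}, it shortens long cyclic covers, but here the cost of shortening is exponential in their length. We show that this cost is paid only on a sublattice of small rank.

The theorem applies to every tower that eventually enters each subgroup of finite index. It does not settle the conjectures for the remaining towers, and in particular not for congruence towers; see Remark \ref{limits}.

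\section{Preliminaries}
Modules are left modules, and matrices act on row vectors from the right. We call a degree $i\geq 0$ \textbf{low} if $2i\leq n-2$.

\subsection{Arithmetic lattices and walls}
\begin{definition}
A closed hyperbolic manifold $M=\Gamma\backslash\HH^n$, $n\geq2$, is \textbf{filled by hypersurfaces} if there is a locally finite $\Gamma$-invariant family of hyperplanes of $\HH^n$ whose complementary regions are bounded. We call these hyperplanes \textbf{walls}.
\end{definition}

This property depends only on the commensurability class of $\Gamma$. For a cocompact reflection group one takes the mirrors. For an arithmetic lattice of simplest type, that is, one defined by a quadratic form over a totally real field, suitable finitely many orbits of rational hyperplanes will do \cite{BHW}.

Let $M$ be filled by hypersurfaces. Then $\Gamma$ acts freely and cocompactly on the CAT(0) cube complex $X$ dual to the walls \cite{Sageev,BHW}. The hyperplanes of $X$ correspond to the walls, and two of them cross exactly when the walls do. By Agol's theorem \cite{AgolHaken}, $\Gamma\backslash X$ has a special finite cover. Our results are unaffected by passing to a subgroup of finite index, so \emph{we assume from now on that $\Gamma\backslash X$ is special and that $M$ is orientable}. By \cite{HW} this has the following consequences.
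\begin{enumerate}
\item[(W1)] The walls have $\Gamma$-invariant coorientations, and two walls in one orbit do not cross. Thus a wall projects to a closed embedded two-sided hypersurface in every finite cover of $M$.
\item[(W2)] Consider the right-angled Artin group with one generator for each orbit of walls, where two generators commute if their orbits contain crossing walls. Then $\Gamma$ embeds in this group, and a combinatorial geodesic of $X$ spells a reduced word. In particular it has no subword $s^{\pm1}ws^{\mp1}$ in which all letters of $w$ commute with the generator $s$.
\end{enumerate}

We triangulate $M$ and put $C=C_*(\HH^n)\otimes_\ZZ L$, with the diagonal action. This is a finite free $\ZZ\Gamma$-complex, and $H_*(\Gamma';L)$ is the homology of $\ZZ\otimes_{\ZZ\Gamma'}C$.

\subsection{Division rings and Betti numbers}
Subgroups of right-angled Artin groups are locally indicable and satisfy the strong Atiyah conjecture \cite{LOS}. Hence for $\Lambda<\Gamma$ the division closure of $\QQ\Lambda$ in the algebra of affiliated operators is a division ring $\DD(\Lambda)\subset\DD(\Gamma)$, and ranks over $\DD(\Lambda)$ are von Neumann ranks. We use the following standard facts (\cite[Chapter 10]{LueckBook}, \cite[Section 2]{Kielak}). If $K$ is normal in $\Lambda$, then the subspaces $\DD(K)\gamma$, one for each coset $K\gamma$, have a direct sum. This sum is a subring $\DD(K)*(\Lambda/K)$ of $\DD(\Lambda)$. If $\Lambda/K$ is finite, it equals $\DD(\Lambda)$. If $\Lambda/K$ is free abelian of finite rank, it is an Ore domain with division ring of fractions $\DD(\Lambda)$.

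\begin{lemma}[\cite{Dodziuk}, \cite{KS}]
\label{dodziuk}
Let $S$ be a finite cover of $M$, or the image of a wall in such a cover. Then the complex $\DD(\pi_1S)\otimes_{\ZZ\pi_1S}(C_*(\widetilde S)\otimes L)$ has no homology in low degrees.
\end{lemma}
\begin{proof}
The manifold $S$ is closed and hyperbolic, and a low degree satisfies $2i<\dim S$. For $L=\ZZ$ the claim is Dodziuk's computation of the $L^2$-Betti numbers. By Kielak and Sun, twisting by $L$ multiplies the $L^2$-Betti numbers of a locally indicable group by $\rk L$.
\end{proof}

We need L\"uck's approximation theorem in its version for finite permutation actions.

\begin{lemma}[\cite{Lueck94}, \cite{ES}]
\label{approx}
Let $N<\Gamma$, let $A$ be a matrix over $\ZZ N$, and let $\eps>0$. There is a finite set $E\subset N\setminus\{1\}$ with the following property. If $N$ acts on a set of $d$ elements and no element of $E$ has a fixed point, then the rank of the integer matrix induced by $A$ differs from $d\cdot\rk_{\DD(N)}A$ by at most $\eps d$.
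\end{lemma}

The next result is used only in Section \ref{remaining}. A group is RFRS if it has a descending chain of finite index normal subgroups $\Gamma_j$ with trivial intersection, starting with the group itself, such that $\Gamma_{j+1}$ contains the kernel of $\Gamma_j\to H_1(\Gamma_j;\QQ)$.

\begin{thm}[Chen {\cite[Theorem 1.1 and Corollary A.1]{ChenFp}}]
\label{chen}
Let $\Gamma$ be the fundamental group of a closed hyperbolic $n$-manifold, and assume that it is virtually RFRS. Let $V$ be a finite-dimensional $\FF_p\Gamma$-module, let $2i\neq n$, and let $\eps>0$. Then $\dim H_i(\Gamma';V)\leq\eps[\Gamma:\Gamma']$ for all sufficiently deep $\Gamma'$.
\end{thm}

\subsection{Covolume bounds}
For a subgroup $B<\ZZ^a$, let $\vol(B)$ be its Euclidean covolume in $\RR B$, with $\vol(0)=1$. Its square is a positive integer, so $\vol(B)\geq1$.

\begin{lemma}
\label{covol}
Let $B<\ZZ^a$ and $U<\ZZ^b$. Let $\Phi:\ZZ^b\to\ZZ^a$ be linear, of operator norm at most $\kappa$, where $\kappa\geq1$.
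\begin{enumerate}
\item[a)] $|\tors(\ZZ^a/B)|\leq\vol(B)$.
\item[b)] $\vol(B+\Phi U)\leq\kappa^{\rho}\vol(B)\vol(U)$, where $\rho=\rk(B+\Phi U)-\rk B$.
\item[c)] Both $\vol(\im\Phi)$ and $\vol(\ker\Phi)$ are at most $\kappa^{\rk\Phi}$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) The left side equals $\vol(B)/\vol(\RR B\cap\ZZ^a)$.

b) Write $U=U_0\oplus U_1$ with $U_0=\{u\in U\mid\Phi u\in\RR B\}$. Then $\rk U_1=\rho$. The group $B\oplus\Phi U_1$ has finite index in $B+\Phi U$, and its covolume is $\vol(B)$ times the covolume of $\pi\Phi U_1$, where $\pi$ is the orthogonal projection to $B^\perp$. The map $\pi\Phi$ has norm at most $\kappa$ and factors through the orthogonal projection to $U_0^\perp$. The latter sends $U_1$ to a lattice of covolume $\vol(U)/\vol(U_0)\leq\vol(U)$.

c) The bound for the image is b) with $B=0$ and $U=\ZZ^b$. The primitive lattice $\ker\Phi$ has the same covolume as its orthogonal complement in $\ZZ^b$, which contains the image of the transpose of $\Phi$ with finite index.
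\end{proof}

\section{Characters associated with totally geodesic hypersurfaces}
Let $\Lambda<\Gamma$ have finite index and let $H$ be a wall. For vertices $x,y$ of $X$, let $\omega_{\Lambda,H}(x,y)$ be the number of walls in the orbit $\Lambda H$ that separate $x$ from $y$, counted with the signs given by the coorientations. Fix a vertex $v$. Then $\gamma\mapsto\omega_{\Lambda,H}(v,\gamma v)$ is a homomorphism $\Lambda\to\ZZ$, namely the intersection number with the image of $H$ in $\Lambda\backslash\HH^n$. We call it a \textbf{wall character}. There are finitely many wall characters of $\Lambda$, and we write $W(\Lambda)$ for their real span. The restriction of a wall character to a subgroup of finite index is a sum of wall characters.

\subsection{A tower defined by wall characters}
Put $\Gamma_0=\Gamma$. Let $K_j$ be the common kernel of the wall characters of $\Gamma_j$, and let $\Gamma_{j+1}<\Gamma_j$ be the subgroup on which they are all even. All these groups are normal in $\Gamma$, the $\Gamma_j$ have finite index, $\Gamma_j/K_j$ is free abelian of finite rank, and
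$$
K_{j+1}\leq K_j\leq\Gamma_{j+1}.
$$
The following is a form of Agol's theorem on the RFRS property \cite{AgolRFRS} in which only wall characters are used.

\begin{lemma}
\label{tower}
We have $\bigcap_j\Gamma_j=\bigcap_jK_j=1$. In particular $\Gamma$ is RFRS.
\end{lemma}
\begin{proof}
Let $\gamma\neq1$. Take a combinatorial geodesic from $v$ to $\gamma v$, with edges $e_1,\dots,e_l$ dual to walls $H_1,\dots,H_l$. It suffices to find $j$ such that these walls lie in distinct $\Gamma_j$-orbits. Indeed, then either $\gamma\notin\Gamma_j$, or a wall character of $\Gamma_j$ takes the value $\pm1$ on $\gamma$. In both cases $\gamma\notin\Gamma_{j+1}$.

Suppose that there is no such $j$. Choose $a<b$, with $b-a$ minimal, such that $H_a$ and $H_b$ are equivalent under every $\Gamma_j$. By minimality there is $j$ such that $H_a,\dots,H_{b-1}$ lie in distinct $\Gamma_j$-orbits. For each wall $H$, the function $p_H(x)=\omega_{\Gamma_j,H}(v,x)\bmod2$ is $\Gamma_{j+1}$-invariant. Let $x_a$ and $x_b$ be the endpoints of $e_a$ and $e_b$ on the negative sides of $H_a$ and $H_b$. Choose $g\in\Gamma_{j+1}$ with $gH_a=H_b$. The vertices $gx_a$ and $x_b$ lie on the same side of the carrier of $H_b$, so every wall separating them crosses $H_b$. Hence
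\begin{equation}
\label{parity}
p_H(x_a)=p_H(x_b)\quad\text{if no $\Gamma$-translate of $H$ crosses $H_b$.}
\end{equation}
For $a<c<b$ we have $p_{H_c}(x_a)\neq p_{H_c}(x_b)$, so the letter of $e_c$ commutes with the letter of $e_b$. By (W1), we may apply (\ref{parity}) to $H=H_a$. It shows that the geodesic crosses $H_a$ and $H_b$ with opposite signs. This contradicts (W2).
\end{proof}

\subsection{Kernels of wall characters}
For odd $n$ and $L=\ZZ$, the next lemma is contained in Chen's work \cite{ChenTw}. There it rests on the theorem, proved also by Jaikin-Zapirain, Kudlinska and S\'anchez-Peralta, that twisted $L^2$-Betti numbers are seminorms. The case that we need has a short direct proof.

\begin{lemma}
\label{kernel}
Let $\Lambda<\Gamma$ have finite index, let $\varphi\neq0$ be a rational linear combination of wall characters of $\Lambda$, and let $N=\ker\varphi$. Then $H_i(\DD(N)\otimes_{\ZZ N}C)=0$ in all low degrees.
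\end{lemma}
\begin{proof}
First let $\varphi$ be the character of a hypersurface $S$ in $M_\Lambda=\Lambda\backslash\HH^n$, and let $P$ be $M_\Lambda$ cut along $S$. Take homology over $\DD(\Lambda)$, twisted by $L$. Lemma \ref{dodziuk} and the exact sequence $H_i(S)\to H_i(P)\to H_i(M_\Lambda)$ show that $S$ and $P$ have no homology in low degrees. Their fundamental groups lie in $N$, so the same holds over $\DD(N)$ for each of their lifts to $N\backslash\HH^n$. This manifold is a chain of copies of $P$ glued along copies of $S$, and the Mayer--Vietoris sequence gives the claim.

It remains to show that if the claim holds for two independent rational characters $\psi_1,\psi_2$, then it holds for each non-zero rational combination $\psi$ of them. Put $K=\ker\psi_1\cap\ker\psi_2$, so that $\Lambda/K\cong\ZZ^2$, and put
$$
R=\DD(K)*(\Lambda/K),\qquad R_\psi=\DD(K)*(\ker\psi/K),\qquad V=H_i(R\otimes_{\ZZ\Lambda}C).
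$$
Ore localization is exact, so the homology in question is $\DD(\ker\psi)\otimes_{R_\psi}V$. As $R_\psi$ is a skew Laurent polynomial ring, this vanishes if and only if $R_\psi x$ is finite-dimensional over $\DD(K)$ for every $x\in V$. Using this for $\psi_1$ and then for $\psi_2$, we see that $R_{\psi_2}R_{\psi_1}x$ is finite-dimensional. The two kernels generate a subgroup of finite index in $\Lambda/K$. Thus $Rx$ is finite-dimensional, and so is $R_\psi x$.
\end{proof}

\subsection{Acyclicity over a Novikov ring}
For a homomorphism $\varphi:\Lambda\to\RR$, the Novikov ring $\Nov(\Lambda,\varphi)$ consists of the formal sums $\sum a_\gamma\gamma$, with $a_\gamma\in\QQ$, whose support meets each set $\{\varphi\leq t\}$ in a finite set.

A \textbf{height function of level $j$} is a map $\eta:\Gamma\to\RR$ such that
$$
\eta(u\gamma)=\varphi(u)+\eta(\gamma)\qquad(u\in\Gamma_j,\ \gamma\in\Gamma)
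$$
for some $\varphi\in W(\Gamma_j)$. These maps form a finite-dimensional vector space, and they are also of level $j+1$. Let $\widehat Q_\eta$ be the space of formal rational sums over $\Gamma$ with finitely many terms below each height. Then
$$
\widehat Q_\eta=\Nov(\Gamma_j,\varphi)\otimes_{\QQ\Gamma_j}\QQ\Gamma,
$$
and this is a right $\QQ\Gamma$-module. We call an $r\times r$ matrix $A$ over $\QQ\Gamma$ \textbf{$\eta$-surjective} if it acts surjectively on $\widehat Q_\eta^{\,r}$.

A $\Nov(\Gamma_j,\varphi)$-basis of $\widehat Q_\eta^{\,r}$ is given by the vectors $\gamma e_a$, where $\gamma$ runs through a transversal of $\Gamma_j\backslash\Gamma$ and $e_a$ through the standard basis. If we add to each of these vectors terms of greater height, we obtain another basis, since the change of basis is inverted by a geometric series. It follows that $A$ is $\eta$-surjective if and only if for each $\gamma e_a$ there is $x\in(\QQ\Gamma)^r$ such that all terms of $\gamma e_a-xA$ have height greater than $\eta(\gamma)$. (For necessity, truncate a preimage of $\gamma e_a$.) Thus \emph{$\eta$-surjectivity is an open condition on height functions of level $j$}.

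\subsubsection{Lowest terms}
A height function $\eta$ of level $j$ is constant on the cosets of $K_j$. We call it \textbf{generic} if it is injective on $K_j\backslash\Gamma$. Generic functions exist, by the definition of $K_j$.

Let $\eta$ be generic. Let $\widehat\DD_\eta$ be the space of formal sums with one term in $\DD(K_j)\gamma$ for each coset $K_j\gamma$, and with finitely many non-zero terms below each height. It contains $\widehat Q_\eta$. The sums supported on $\Gamma_j$ form a ring $\widehat\DD$. It is a division ring, because a non-zero element has a single lowest term and this term is invertible. By the Ore property, $\widehat\DD$ contains $\DD(\Gamma_j)$. Therefore
\begin{equation}
\label{expansion}
\DD(\Gamma)\subset\widehat\DD\otimes_{\DD(\Gamma_j)}\DD(\Gamma)=\widehat\DD\otimes_{\QQ\Gamma_j}\QQ\Gamma=\widehat\DD_\eta
\end{equation}
as right $\QQ\Gamma$-modules. So every non-zero $y\in\DD(\Gamma)$ has a lowest term with respect to $\eta$.

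Fix a generic height function $\eta_j$ of each level $j$, and put
$$
\eta_{j,\delta}=\eta_0+\delta\eta_1+\dots+\delta^j\eta_j.
$$
This is generic of level $j$ for all but countably many $\delta>0$, and we consider only such $\delta$. For small $\delta$ it orders any given finite set of $K_j$-cosets lexicographically, according to $(\eta_0,\dots,\eta_j)$. Write a non-zero $y\in\DD(\Gamma)$ as a fraction of level $j$:
$$
y=a^{-1}b,\qquad a\in\DD(K_j)*(\Gamma_j/K_j),\quad b\in\DD(K_j)*(\Gamma/K_j).
$$
For all small $\delta$, the lowest term of $y$ with respect to $\eta_{j,\delta}$ is
$$
\ell_j(y)=\ell_j(a)^{-1}\ell_j(b),
$$
where $\ell_j(a)$ and $\ell_j(b)$ are the lexicographically lowest terms of the finite sums $a$ and $b$.

\begin{lemma}
\label{lowest}
Let $y\in\DD(\Gamma)$ be non-zero. For $g\in\Gamma$, let $\lambda_j(g)$ be the coset $K_j\gamma$ with $\ell_j(gy)\in\DD(K_j)\gamma$.
\begin{enumerate}
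\item[a)] $\ell_j(uy)=u\,\ell_j(y)$ for $u\in\Gamma_j$.
\item[b)] For $k\geq j$ we have $\ell_k(y)=\ell_k(\ell_j(y))$ and $\lambda_k(g)\subset\lambda_j(g)$.
\item[c)] The map $\lambda_j:\Gamma\to K_j\backslash\Gamma$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Left multiplication by $u$ changes all heights by the same amount.

b) Write $y=a^{-1}b$ as a fraction of level $k$. It is also a fraction of level $j$. The terms $\ell_j(a)$ and $\ell_j(b)$ are subsums of $a$ and $b$, so $\ell_j(a)^{-1}\ell_j(b)$ is again a fraction of level $k$. Since the order is lexicographic, these subsums have lowest terms $\ell_k(a)$ and $\ell_k(b)$. This proves the first claim, and shows that $\ell_k(y)$ and $\ell_j(y)$ lie in the same space $\DD(K_j)\gamma$. Applying this to $gy$ gives the second claim.

c) We show by induction on $j$ that $\lambda_j(ug)=\lambda_j(g)$, with $u\in\Gamma$, implies $u\in K_j$. First, $u\in\Gamma_j$. This is clear for $j=0$, and for $j>0$ part b) and the induction hypothesis give $u\in K_{j-1}\leq\Gamma_j$. Now a) gives $u\lambda_j(g)=\lambda_j(g)$, so $u\in K_j$. Thus $\lambda_j$ induces an injective $\Gamma_j$-equivariant map from $K_j\backslash\Gamma$ to itself. There are finitely many $\Gamma_j$-orbits, so this map is surjective.
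\end{proof}

\subsubsection{Inverting matrices}
\begin{lemma}
\label{invert}
Let $A$ be a square matrix over $\QQ\Gamma$ which is invertible over $\DD(\Gamma)$. For every sufficiently large $j$, the matrix $A$ is $\eta_{j,\delta}$-surjective for all sufficiently small $\delta$.
\end{lemma}
\begin{proof}
We use induction on the size $r$ of $A$, the case $r=0$ being trivial. After permuting the rows we may write
$$
A=\begin{pmatrix}A'&w\\ x&z\end{pmatrix},
$$
where $A'$ has size $r-1$ and is invertible over $\DD(\Gamma)$. Then $y=z-xA'^{-1}w$ is non-zero. Suppose that the lemma holds for $A'$ at all levels $j\geq j_0$.

Let $j\geq j_0$ and let $\eta=\eta_{j,\delta}$ with $\delta$ small. The matrix $A'$ acts surjectively on $\widehat Q_\eta^{\,r-1}$, and by (\ref{expansion}) it acts bijectively on $\widehat\DD_\eta^{\,r-1}$. Hence for every $g\in\Gamma$ the vector $gxA'^{-1}$ lies in $\widehat Q_\eta^{\,r-1}$. It follows that $gy\in\widehat Q_\eta$ and that
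\begin{equation}
\label{schur}
(0,\,gy)=(-gxA'^{-1},\,g)\,A\in\widehat Q_\eta^{\,r}A.
\end{equation}

Taking $j=j_0$, we see that all the elements $\ell_{j_0}(gy)$ lie in the group ring $\QQ\Gamma$. By Lemma \ref{lowest}~a), they are left translates of finitely many elements. By Lemma \ref{tower}, for all large $j$ none of their supports contains two elements of one $K_j$-coset. Fix such a $j\geq j_0$. By Lemma \ref{lowest}~b), each $\ell_j(gy)$ is a monomial $c_g\gamma_g$, with $c_g\in\QQ^\times$ and $\gamma_g\in\Gamma$. By parts a) and c), the map $g\mapsto\gamma_g$ is onto $\Gamma$.

Choose finitely many $g$ such that the $\gamma_g$ form a transversal of $\Gamma_j\backslash\Gamma$. For small $\delta$, each $c_g^{-1}gy$ equals $\gamma_g$ plus terms of greater height. These elements therefore form a basis of $\widehat Q_\eta$ over the Novikov ring of $\Gamma_j$. By (\ref{schur}), the image of $A$ contains $0\oplus\widehat Q_\eta$. As $A'$ is $\eta$-surjective, so is $A$.
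\end{proof}

\begin{thm}
\label{character}
There are a subgroup $\Lambda<\Gamma$ of finite index and an epimorphism $\varphi:\Lambda\to\ZZ$, with kernel $N$, such that in all low degrees
$$
H_i(\Nov(\Lambda,\varphi)\otimes_{\ZZ\Lambda}C)=0\qquad\text{and}\qquad H_i(\DD(N)\otimes_{\ZZ N}C)=0.
$$
\end{thm}
\begin{proof}
By Lemma \ref{dodziuk}, $\DD(\Gamma)\otimes C$ is exact in low degrees. We split a basis of $C_i$ inductively as $I_i\sqcup I_i'$, starting with $I_0'=\emptyset$, so that the $i$-cycles over $\DD(\Gamma)$ project isomorphically onto the $I_i$-coordinates. If $i$ is low, then $\partial_{i+1}$ maps onto these cycles. So we can choose $I'_{i+1}$ such that the block $A_i$ of $\partial_{i+1}$ with rows $I'_{i+1}$ and columns $I_i$ is square and invertible over $\DD(\Gamma)$. The complement $I_{i+1}$ then has the required property.

Apply Lemma \ref{invert} to the direct sum of the $A_i$. By openness, all $A_i$ are $\eta$-surjective for a height function $\eta$, of some level $j$, whose character $\varphi$ is a non-zero rational combination of wall characters of $\Lambda=\Gamma_j$. After multiplying $\eta$ by a positive rational number we have $\varphi(\Lambda)=\ZZ$. Lemma \ref{kernel} gives the second claim.

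The ring $\Nov(\Lambda,\varphi)$ lies in a skew Laurent series ring over $\DD(N)$, which is a division ring. Hence a surjective square matrix over it is also injective, and the $A_i$ act bijectively over $\widehat Q_\eta$. Consider a cycle of low degree $i$ in $\widehat Q_\eta\otimes_{\ZZ\Gamma}C=\Nov(\Lambda,\varphi)\otimes_{\ZZ\Lambda}C$. Since $A_i$ is surjective, we can subtract a boundary to make its $I_i$-coordinates zero. The resulting cycle is supported on $I_i'$. It vanishes, because $A_{i-1}$ is injective (or $I_0'=\emptyset$).
\end{proof}

\section{Torsion in finite covers}
We fix $\Lambda$, $\varphi$ and $N$ as in Theorem \ref{character}.

\subsection{Raising cycles}
Choose a smooth function $\vartheta:\HH^n\to\RR$ with $\vartheta(\gamma x)=\varphi(\gamma)+\vartheta(x)$ for $\gamma\in\Lambda$, for which $0$ is a regular value. The conclusions of Theorem \ref{character} do not depend on the triangulation. So we now define $C$ by a $\Lambda$-invariant triangulation in which $\vartheta^{-1}(\ZZ)$ is a subcomplex. A simplex has \textbf{height} $k\in\ZZ$ if its interior lies over $[k,k+1)$. The boundary map does not lower heights. For integers $a\leq b$, let $C[a,b]$ be the subcomplex of chains in $\vartheta^{-1}[a,b]$. It is a finite free $\ZZ N$-complex. We fix a $\ZZ\Lambda$-basis of $C$ whose elements are each supported on one simplex of height $0$.

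\begin{lemma}
\label{raise}
There are integers $m,c\geq1$ and $\ZZ\Lambda$-linear maps $\sigma:C_i\to C_{i+1}$, for all low $i$, with the following properties.
\begin{enumerate}
\item[a)] $\sigma$ does not raise heights, and lowers them by at most $c$.
\item[b)] $f=m-\partial\sigma-\sigma\partial$ raises heights by at least $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The free complex $\Nov(\Lambda,\varphi)\otimes C$ is exact in low degrees, so there are linear maps $\widehat\sigma$ with $\partial\widehat\sigma+\widehat\sigma\partial=1$ in these degrees. Write $\widehat\sigma=\sigma_-+\sigma_+$, where $\sigma_+$ consists of the terms that raise the height. On each basis element $\sigma_-$ has finitely many terms. Let $m$ be a common denominator of their coefficients and put $\sigma=m\sigma_-$. Then $f=m(\partial\sigma_++\sigma_+\partial)$.
\end{proof}

\subsection{Torsion up to a bounded exponent}
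\begin{thm}
\label{exponent}
Let $i$ be a low degree. There is a constant $c_1$ with the following property. For every $\eps\in(0,1)$ there is an integer $h\geq1$ such that
$$
\log\bigl|m^h\cdot\tors H_i(\Lambda';L)\bigr|\leq4c_1\eps\,[\Lambda:\Lambda']
$$
for all sufficiently deep $\Lambda'<\Lambda$.
\end{thm}
\begin{proof}
Over $\DD(N)$, the $i$-th homology of $C[-c,0]$ is finite-dimensional and that of $C$ is zero. So there is $J\geq2c$ such that the map
\begin{equation}
\label{dies}
H_i(\DD(N)\otimes_{\ZZ N}C[-c,0])\longrightarrow H_i(\DD(N)\otimes_{\ZZ N}C[-J,J])
\end{equation}
is zero. Fix an integer $h\geq J/\eps$. Let $\Lambda'$ be a subgroup of finite index $d$ in $\varphi^{-1}(h\ZZ)$, so that $[\Lambda:\Lambda']=hd$.

\medskip\noindent\emph{Step 1: cutting the cover open.} The set
$$
\Omega=\{(\Lambda'\gamma,t)\in(\Lambda'\backslash\Lambda)\times\ZZ\mid t\equiv\varphi(\gamma)\bmod h\}
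$$
carries the right $\Lambda$-action $(\Lambda'\gamma,t)\beta=(\Lambda'\gamma\beta,t+\varphi(\beta))$. This action commutes with the shift $\tau:t\mapsto t+h$. Put $C'=\ZZ[\Omega]\otimes_{\ZZ\Lambda}C$. It is the chain complex of the infinite cyclic cover of $\Lambda'\backslash\HH^n$ induced by $\RR\to\RR/h\ZZ$. The subset $\Omega_0=\{t=0\}$ is the $N$-set $\Lambda'\backslash\varphi^{-1}(h\ZZ)$, which has $d$ elements, and $C'=\ZZ[\Omega_0]\otimes_{\ZZ N}C$. We put $C'[a,b]=\ZZ[\Omega_0]\otimes_{\ZZ N}C[a,b]$, and we write $Z[a,b]$ and $B[a,b]$ for its cycles and boundaries of degree $i$.

The complex $C'$ inherits a $\ZZ$-basis and the maps of Lemma \ref{raise}. The number of basis elements of each height is a fixed multiple of $d$. The maps $\partial$ and $\sigma$ come from fixed matrices over $\ZZ\Lambda$ acting on a permutation module, so their operator norms are bounded independently of $\Lambda'$ and $h$. Below, $c_1$ is a sufficiently large constant depending only on these bounds and on $m$. In particular it does not depend on $\eps$, $J$, $h$ or $\Lambda'$.

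The cokernel of the injective map $1-\tau:C'[0,0]\to C'[0,h]$ is $\ZZ\otimes_{\ZZ\Lambda'}C$. This gives an exact sequence
\begin{equation}
\label{MV}
H_i(C'[0,0])\xrightarrow{1-\tau}H_i(C'[0,h])\longrightarrow H_i(\Lambda';L)\longrightarrow H_{i-1}(C'[0,0]).
\end{equation}
For an $i$-cycle $z$ of $C'$ we write $[z]$ for its class in $H_i(\Lambda';L)$. Put
$$
Z=Z[h-c,h],\qquad B=B[h-J,h+J].
$$

\medskip\noindent\emph{Step 2: a rank bound.} For all sufficiently deep $\Lambda'$ we have
\begin{equation}
\label{rank}
\rk(Z+B)-\rk B\leq\eps d.
\end{equation}
Indeed, after applying $\tau^{-1}$, the left side is the rank of $H_i(C'[-c,0])\to H_i(C'[-J,J])$. This rank equals
$$
\rk C'_i[-c,0]-\rk\bigl(\partial_i\text{ on }C'[-c,0]\bigr)-\rk\bigl(\partial_{i+1}\text{ on }C'[-J,J]\bigr)+\rk\bigl(\partial_{i+1}\text{ on }C'[-J,J]/C'[-c,0]\bigr).
$$
The three maps are induced by fixed matrices over $\ZZ N$. Over $\DD(N)$ the same expression is the rank of (\ref{dies}), which is zero. By Lemma \ref{approx}, (\ref{rank}) holds provided that no element of a certain finite set $E\subset N\setminus\{1\}$ has a fixed point in $\Omega_0$. This is so whenever $\Lambda'$ lies in a finite index normal subgroup of $\Lambda$ that is disjoint from $E$. Such a subgroup exists by Lemma \ref{tower}. From now on we assume (\ref{rank}).

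\medskip\noindent\emph{Step 3: moving cycles to the top.} Let $\sigma_h$ agree with $\sigma$ on basis elements of height less than $h$, and let it vanish on the others. Put $g=m-\partial\sigma_h$ on $C'_i$. For a cycle $z$ we have $[gz]=m[z]$ and
$$
gz=mz-\partial\sigma_hz=fz+\partial(\sigma-\sigma_h)z.
$$
Let $z\in Z[k,h]$. The first expression shows that $gz$ is supported over $(-\infty,h]$. The second shows that its terms have height at least $\min(k+1,h-c)$. Hence $g^h$ maps $Z[0,h]$ into $Z$, and $g$ maps $Z$ into itself. For $z\in Z$ the chain $\sigma_hz$ lies in $C'[h-2c,h]$, so $gz-mz\in B$. By induction,
\begin{equation}
\label{scalar}
g^hz-m^hz\in B\qquad\text{for all }z\in Z.
\end{equation}

\medskip\noindent\emph{Step 4: the classes that come from $Z$.} Let $I$ be the image of $Z$ in $H_i(\Lambda';L)$. Put
$$
U=Z[0,0]\oplus C'_{i+1}[0,h],\qquad\Phi(w,u)=g^h(w-\tau w+\partial u).
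$$
By (\ref{MV}), the cycles $w-\tau w+\partial u$ with $(w,u)\in U$ are exactly the $z\in Z[0,h]$ with $[z]=0$. So $\Phi U$ lies in $Z$ and maps to zero in $I$. The elements of $B$ also have class zero. We obtain a surjection
$$
(Z+B)/(\Phi U+B)\longrightarrow I.
$$
Its kernel is finite. Indeed, if $z\in Z$ and $[z]=0$, then $g^hz\in\Phi U$, and so $m^hz\in\Phi U+B$ by (\ref{scalar}). Lemma \ref{covol}~a) now gives $|\tors I|\leq\vol(\Phi U+B)$.

By Lemma \ref{covol}~c) we have $\log\vol(B)\leq c_1Jd$ and $\log\vol(U)=\log\vol(Z[0,0])\leq c_1d$. The formula for $\Phi$ defines a map on $C'_i[0,0]\oplus C'_{i+1}[0,h]$ of operator norm at most $e^{c_1h}$. By (\ref{rank}), the rank of $\Phi U+B$ exceeds that of $B$ by at most $\eps d$. Therefore Lemma \ref{covol}~b) gives
\begin{equation}
\label{torsI}
\log|\tors I|\leq c_1(Jd+d+\eps hd).
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.} Let $T=\tors H_i(\Lambda';L)$, and let $T_1<T$ consist of the classes that come from $Z[0,h]$. By (\ref{MV}), $T/T_1$ embeds in $\tors H_{i-1}(C'[0,0])$. So $\log|T/T_1|\leq c_1d$, by Lemma \ref{covol}~a) and c). By Step 3 we have $m^hT_1\subset\tors I$. Using (\ref{torsI}) and $1\leq J\leq\eps h$, we obtain
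$$
\log|m^hT|\leq\log|T/T_1|+\log|m^hT_1|\leq c_1(Jd+2d+\eps hd)\leq4c_1\eps hd.\qedhere
$$
\end{proof}

\subsection{The remaining torsion}
\label{remaining}
\begin{thm}
\label{main}
Let $M=\Gamma\backslash\HH^n$ be a closed hyperbolic manifold which is filled by hypersurfaces, for instance an arithmetic manifold of simplest type. Let $L$ be a $\ZZ\Gamma$-module which is free of finite rank over $\ZZ$. For every $\eps>0$ there is a subgroup $\Gamma_\eps<\Gamma$ of finite index such that
$$
\log|\tors H_i(\Gamma';L)|\leq\eps\,[\Gamma:\Gamma']
$$
for every subgroup $\Gamma'<\Gamma_\eps$ of finite index and every $i\neq(n-1)/2$.
\end{thm}
\begin{proof}
As in Section 2, we may assume that $M$ is orientable and that (W1) and (W2) hold. It suffices to treat one degree at a time.

Let $i$ be low and put $T=\tors H_i(\Gamma';L)$. By Theorem \ref{exponent} there is an integer $e\geq1$, independent of $\Gamma'$, such that $\log|eT|\leq\frac{\eps}{2}[\Gamma:\Gamma']$ for all sufficiently deep $\Gamma'$. The space $T/pT$ embeds in $H_i(\Gamma';L/pL)$, so
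$$
\log|T/eT|\leq\sum_{p^a\,\|\,e}a\log p\cdot\dim H_i(\Gamma';L/pL).
$$
The sum runs over a fixed finite set of primes, and $\Gamma$ is RFRS by Lemma \ref{tower}. By Theorem \ref{chen}, the sum is at most $\frac{\eps}{2}[\Gamma:\Gamma']$ for all sufficiently deep $\Gamma'$. This proves the claim for $i<(n-1)/2$.

Let $i>(n-1)/2$. By Poincar\'e duality and the universal coefficient theorem,
$$
|\tors H_i(\Gamma';L)|=|\tors H_{n-1-i}(\Gamma';L^\vee)|,\qquad L^\vee=\operatorname{Hom}(L,\ZZ).
$$
The degree $n-1-i$ is low or negative, so the claim follows from the first case applied to $L^\vee$.
\end{proof}

In even dimensions all arithmetic lattices are of simplest type, and no degree is excluded.

\begin{cor}
Let $M$ be a closed arithmetic hyperbolic manifold of even dimension. Let $(M_k)$ be a sequence of connected finite covers of $M$ such that each connected finite cover of $M$ is covered by $M_k$ for all large $k$. Then
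$$
\lim_{k\to\infty}\frac{\log|\tors H_i(M_k;\ZZ)|}{\vol(M_k)}=0\qquad\text{for all }i.
$$
\end{cor}
\begin{proof}
We may take $\Gamma_\eps$ to be normal. Then $\pi_1M_k<\Gamma_\eps$ for all large $k$.
\end{proof}

\begin{remark}
\label{limits}
\begin{enumerate}
\item The corollary applies, for example, to the tower whose $k$-th group is the intersection of all subgroups of index at most $k$. The proof needs covers that factor through long cyclic covers of $\Lambda\backslash\HH^n$. Congruence covers do not, so the conjecture of \cite{BV} for congruence towers is not proved here. Nor do we obtain anything in the degree $(n-1)/2$, where Lemma \ref{kernel} fails and exponential growth is expected.
\item Theorem \ref{chen} is taken from a recent preprint, whose proof in turn uses a preprint of Goel on Dirichlet $L$-values. Theorems \ref{character} and \ref{exponent} do not depend on it. Without Theorem \ref{chen}, they give the bound of Theorem \ref{main} for the part of the torsion that is prime to a fixed integer depending only on $M$ and $L$.
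\end{enumerate}
\end{remark}

\end{document}
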